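\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}
\numberwithin{theorem}{section}
\numberwithin{remark}{section}
\newcommand{\dd}{{\rm d}}
\newcommand{\Oh}{{\cal O}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\Proof}{\noindent\textbf{Proof.\ }}

\begin{document}

\title{On the uniform-in-time integration of high-dimensional stochastic gradient systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Weak error estimates for Brownian dynamics normally deteriorate with the dimension, and over long times their constants depend on the rate of mixing. We show that both dependences can be removed. For any potential whose Hessian is bounded by $L$, we construct a three-stage implicit integrator which recycles part of its noise, preserves the Gibbs measure and takes random steps of size about $h$. Its total variation error is at most $K(Lh)^{3/2}|\log Lh|\sqrt H$ at every time $T\ge 1/L$, where $H$ is the relative entropy of the initial law and $K$ is an absolute constant. No convexity, dissipativity, spectral gap or higher smoothness is assumed. Combined with a recent log-concave sampler, the method reaches a fixed accuracy with $LT(1+H)^{1/3}$ force evaluations, up to subpolynomial factors. We prove that the exponents $3/2$ and $1/3$ cannot be improved by any algorithm.
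\end{abstract}

\section{Introduction}

We consider the stochastic gradient system
\begin{equation}
\dd X=-\nabla V(X)\,\dd t+\sqrt2\,\dd B,\qquad X(0)\sim\mu, \label{sde}
\end{equation}
where $B$ is a $d$-dimensional Wiener process. Other noise strengths reduce to this one by rescaling. The invariant distribution is the Gibbs measure $\pi\propto e^{-V}$. Simulations of (\ref{sde}) serve two purposes. One is to average over $\pi$. The other is to compute the law of $X(T)$, which determines relaxation curves, transition probabilities and time correlation functions.

Leimkuhler, Matthews and Tretyakov \cite{LMT} connected the two regimes for the non-Markovian scheme of \cite{LM},
\begin{equation}
X_{k+1}=X_k-h\nabla V(X_k)+\sqrt{h/2}\,(\xi_k+\xi_{k+1}), \label{lm}
\end{equation}
in which each standard Gaussian vector $\xi_k$ is used twice. By a Talay--Tubaro expansion \cite{TT} they showed that its weak error is $C_0(T)h+\Oh(h^2)$, with $C_0(T)$ decaying exponentially. The constants come from decay estimates for the Kolmogorov equation. They therefore depend on the dimension, on high derivatives of $V$ and on the rate of convergence to equilibrium. For a molecular system the dimension is large, and metastability makes that rate exponentially small. One would like to know whether the stepsize can instead be chosen from the stiffness $L=\sup\|\nabla^2V\|$ and from the distance of the initial law to equilibrium.

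To our knowledge, later work does not answer this question. Total variation bounds for the Euler--Maruyama method on finite intervals grow polynomially in $d$ and $T$ \cite{Dal,MFWB}. Time-uniform estimates rest on contraction or on exponential decay of derivatives \cite{AC,CDO,LLW}. Randomized midpoint methods \cite{SL,CCLZ} and rejection sampling on path space \cite{CCRZ} lower the power of $d$ but do not remove it. Nearly dimension-free bounds are known for low-dimensional marginals of the stationary law, under convexity and sparsity assumptions \cite{CCNW}. Very recently it was shown that $\pi$ itself can be sampled with $d^{o(1)}$ force evaluations when it is well conditioned \cite{OAI}, or more generally satisfies a functional inequality \cite{Guo}. These results concern the steady state only.

The method of this article is built from the conditional distributions
\[
R_u(y,\dd x)\propto\exp\Big(-V(x)-\frac{|x-y|^2}{2u}\Big)\dd x
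\]
of the proximal sampler \cite{LST,CCSW}. A draw from $R_u(y,\cdot)$ is a stochastic analogue of a backward Euler step. For $Lu\le1/4$ this distribution is strongly log-concave and well conditioned, whether or not $V$ is convex. A step $X\mapsto X^+$ of size $\tau=4u$ consists of three draws:
\begin{equation}\label{scheme}
\begin{aligned}
Y^{(1)}&=X+\sqrt u\,\xi_1, & X^{(1)}&\sim R_u(Y^{(1)},\cdot),\\
Y^{(2)}&=X^{(1)}+\sqrt u\,\xi_2, & X^{(2)}&\sim R_u(Y^{(2)},\cdot),\\
Y^{(3)}&=X^{(2)}+(X^{(1)}-Y^{(1)}),\qquad & X^{+}&\sim R_u(Y^{(3)},\cdot).
\end{aligned}
\end{equation}
As in (\ref{lm}), one random increment is used twice, here after a delay of one stage. The stepsizes are drawn uniformly from $[h,2h]$, apart from adjustments described in Section~2. For the resulting approximation $\bar X(T)$ we prove
\begin{equation}\label{main}
\sup_{T\ge1/L}d_{\rm TV}\big({\rm Law}\,\bar X(T),{\rm Law}\,X(T)\big)\le K(Lh)^{3/2}\log\frac1{Lh}\,\sqrt{H(\mu)},
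\end{equation}
where $H(\mu)$ is the entropy of $\mu$ relative to $\pi$ and $K$ is an absolute constant (Theorem~\ref{thm1}). Implementing the draws by the algorithm of \cite{OAI,Guo} gives accuracy $\varepsilon$ with $LT(1+H/\varepsilon^2)^{1/3}$ force evaluations, up to subpolynomial factors (Theorem~\ref{thm2}). Conversely, the order of $H^{1/3}$ evaluations are needed already for $d=2$ (Theorem~\ref{thm3}).

Several ingredients have precedents. Integrators which preserve $\pi$ exactly were analysed on finite intervals in \cite{BV}. Reflections have been combined with the proximal sampler to speed up mixing \cite{PBPS,YGC}. Legoll and Leli\`evre \cite{LL} obtained time-uniform bounds on coarse-graining errors by charging them to the dissipated entropy, and we do the same for discretization errors. The exponent $3/2$ is familiar from randomized quadrature and pathwise approximation \cite{HM,SL,CLW}, and our lower bound adapts the random-bump argument of that theory.

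\section{Preliminaries}

The letters $K$ and $c$ denote positive absolute constants which may change from line to line, and $\Oh(\cdot)$ hides only such constants. We write $A=\nabla^2V$, $\|\cdot\|$ for the operator norm and $|\cdot|$ for the Euclidean or Hilbert--Schmidt norm. For a measure $\nu$ we write $\nu\varphi=\int\varphi\,\dd\nu$, and $\|\cdot\|_\nu$ is the norm of $L^2(\nu)$. Adjoints and the product $\langle\cdot,\cdot\rangle$ refer to $L^2(\pi)$. The relative entropy and Fisher information of $\nu=f\pi$ are the convex functionals
\[
H(\nu)=\pi(f\log f),\qquad I(\nu)=\pi(|\nabla f|^2/f).
\]
The semigroup $P_t$ of (\ref{sde}) has generator $\cL=\Delta-\nabla V\cdot\nabla=-\nabla^*\nabla$.

Suppose that $\|A\|\le1$, and let $\bP_t=e^{t(\cL-A)}$ act on vector fields. For $0<t\le1$ we have the standard bounds (see \cite[Sections 3.2 and 4.7]{BGL})
\begin{gather}
\nabla P_t\varphi=\bP_t\nabla\varphi,\qquad|\bP_t\alpha|\le e^tP_t|\alpha|,\qquad I(\nu P_t)\le e^{2t}I(\nu), \label{grad}\\
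t|\nabla P_t\varphi|^2\le K\big(P_t\varphi^2-(P_t\varphi)^2\big). \label{revP}
\end{gather}
For $u\le1/4$ the potential of $R_u(y,\cdot)$ has Hessian at least $3/(4u)$. Talagrand's inequality \cite[Chapter 9]{BGL} then bounds the Wasserstein distance by the Kullback--Leibler divergence:
\begin{equation}
W_2^2(\nu,R_u(y,\cdot))\le3u\,{\rm KL}(\nu\,|\,R_u(y,\cdot)). \label{tal}
\end{equation}
From $V(x-\zeta)\le V(x)-\zeta\cdot\nabla V(x)+|\zeta|^2/2$ we get $\pi e^{\zeta\cdot\nabla V}\le e^{|\zeta|^2/2}$. Averaging over $\zeta\sim\mathcal N(0,{\rm Id}/2)$ gives
\begin{equation}
\pi\exp(|\nabla V|^2/4)\le2^{d/2}. \label{subg}
\end{equation}

We also use Stone's form of the renewal theorem \cite[Section VII.2]{Asm}. Let $0=t_0<t_1<\cdots$ have independent increments uniform on $[1,2]$. Then, on $[0,\infty)$,
\begin{equation}
\E\sum_{k\ge0}\delta_{t_k}=\tfrac23\,\dd t+\mathcal U,\qquad|\mathcal U|([t,\infty))\le Ke^{-ct}, \label{stone}
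\end{equation}
for a signed measure $\mathcal U$.

\medskip
\noindent\textbf{The time grid.} Fix an integer $n\ge2$, and put $h=1/(nL)$ and $\ell_0=2^{-\lceil3\log_2n\rceil}/L$. Divide the time axis into windows of lengths
\[
\ell_0,\ \ell_0,\ 2\ell_0,\ 4\ell_0,\ \ldots,\ 1/(2L),\ 1/L,\ 1/L,\ \ldots
\]
The method first replaces $X(0)$ by a draw from $R_{\ell_0}(X(0)+\sqrt{\ell_0}\,\xi,\cdot)$, without advancing time. In a window of length $\ell$ it then takes steps (\ref{scheme}) whose sizes are independent and uniform on $[\ell/n,2\ell/n]$. A step which would cross the end of the window, or the output time $T$, is shortened to end there. This defines $\bar X(T)$, whose law includes the average over the grid. The number of draws is at most $Kn(LT+\log n)$.

The substitution $x=\sqrt\ell\,\tilde x$, $t=\ell\tilde t$ preserves the form of (\ref{sde}) and (\ref{scheme}). It leaves $H$ unchanged and multiplies $L$ and $I$ by $\ell$. Each window can thus be normalized to have length one, with $\|A\|\le1$ and $h=1/n$.

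\medskip
\noindent\textbf{The step as a Gibbs sampler.} Put $s=\sqrt u$. Extend the state to $(x,z)$ with $z=(z_1,z_2)\in\R^{2d}$, and let $\hat\pi=\pi\otimes\mathcal N(0,{\rm Id})$. Set
\begin{gather*}
\partial_0=s\nabla_x,\quad\partial_i=\nabla_{z_i},\qquad n_1=(1,0),\quad n_2=(0,1),\quad n_3=(-1,0),\\
D_j=\partial_0-n_j^1\partial_1-n_j^2\partial_2 .
\end{gather*}
The operator $D_j$ differentiates along the affine space $\{(x+s\zeta,z-n_j\zeta):\zeta\in\R^d\}$, on which $y=x+s\,n_j\cdot z$ is constant. Let $\Pi_j$ resample the state from $\hat\pi$ conditioned on this space. The new $x$ has law $R_u(y,\cdot)$. Hence (\ref{scheme}) amounts to drawing $z=(\xi_1,\xi_2)$, applying $\Pi_1,\Pi_2,\Pi_3$ and discarding $z$. In particular its kernel $Q_u$ preserves $\pi$.

The analysis also needs incomplete steps. The reversible diffusion with generator $-D_j^*D_j$ (adjoint in $L^2(\hat\pi)$) is a gradient system in $\zeta$ with Hessian ${\rm Id}+uA$. Its semigroup converges to $\Pi_j$ when $Lu\le1/4$. Run this diffusion in stage $j$ for a time $r_j\in[0,\infty]$, and put $\kappa_j=1-e^{-r_j}$. We denote by $Q_u^\theta$ the resulting $\pi$-preserving kernel on $\R^d$ for
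\[
\kappa=(1,\theta-1,0)\quad(1\le\theta\le2),\qquad\kappa=(1,1,\theta/2-1)\quad(2\le\theta\le4).
\]
Thus $\theta=\kappa_1+\kappa_2+\kappa_3+\kappa_1\kappa_3$. We have $Q^4_u=Q_u$, and $Q^1_{\ell_0}$ is the preliminary move.

\section{Main result}

The linear case shows what is to be gained.\medskip

\noindent\textbf{Example 3.1}. Let $V=|x|^2/2$ and $\mu=\mathcal N(x_0,{\rm Id})$, so that $H(\mu)=|x_0|^2/2$ and $X(T)\sim\mathcal N(e^{-T}x_0,{\rm Id})$. After $N\ge1$ steps of (\ref{lm}), each coordinate has variance $1-h(1-h)^{2N-1}$. At a fixed time the total variation error therefore tends to one as $h\sqrt d\to\infty$, even if $x_0=0$. The same is true of the Euler--Maruyama method. The step (\ref{scheme}) keeps the covariance equal to ${\rm Id}$ and multiplies the mean by
\[
(1+u)^{-3}+(1+u)^{-2}-(1+u)^{-1}=e^{-4u}+\Oh(u^3).
\]
For small $h$, a sequence of such steps has error $\Oh(h^2\sqrt{H(\mu)})$ for all $d$ and $T$.\medskip

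Our only hypothesis is the following.\medskip

\noindent\textbf{Assumption 3.1} \textit{The potential $V$ belongs to $C^2(\R^d)$, $\|\nabla^2V\|\le L$, and $e^{-V}$ is integrable.}\medskip

In Lemmas \ref{lem1}--\ref{lem6} we work in a normalized window, so $\|A\|\le1$, $h=1/n$ and $u\le1/4$. We also suppose there that $V$ is smooth with bounded derivatives of order two and higher, that test functions and densities belong to $C_b^\infty$, and that densities are bounded away from zero. All our kernels preserve these properties. Every function which occurs then has derivatives bounded by polynomials in $|\nabla V|$ and $|z|$. By (\ref{subg}) this justifies the differentiations and integrations by parts. No constant depends on this extra regularity, which is removed in the proof of Theorem~\ref{thm1}.

The first lemma writes the local error as a pairing of two gradients through a matrix of small operator norm. It is the reason why $d$ never appears.

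\begin{lemma}\label{lem1}
Let $X\sim\pi$ and $X^\theta\sim Q_u^\theta(X,\cdot)$. There are random matrices $J$ and $\Theta$, not depending on the functions $f$ and $g$, with $\|J-{\rm Id}\|+\|\Theta\|\le Ku$ and
\begin{gather}
\nabla(Q_u^{\theta*}f)(X^\theta)=\E[J\nabla f(X)\,|\,X^\theta], \label{comm}\\
\partial_u\langle f,Q^\theta_ug\rangle-\theta\langle f,Q^\theta_u\cL g\rangle=\E[\nabla f(X)\cdot\Theta\nabla g(X^\theta)]. \label{defect}
\end{gather}
For the complete step, the right-hand side of (\ref{defect}) equals
\begin{equation}
u\int\E[\nabla f(X)\cdot A(\hat X^\theta)\nabla g(X^4)]\,\gamma(\dd\theta)+\E[\nabla f(X)\cdot\Theta'\nabla g(X^4)]. \label{refined}
\end{equation}
Here $\|\Theta'\|\le Ku^2$, the pair $(X,\hat X^\theta)$ has the law of $(X,X^\theta)$, and
\[
\gamma=2\delta_1+2\delta_2+4\delta_4-2\cdot1_{[1,2]}\dd\theta-3\cdot1_{[2,4]}\dd\theta
\]
has total mass zero.
\end{lemma}

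\Proof Consider the stationary trajectory in $(x,z)$ which leads from $X$ to $X^\theta$ through the three stages. We represent an infinite stage by two infinite paths of the diffusion, one issuing from the entry point and one ending at the exit point, conditionally independent given the affine space. This is consistent because $\Pi_j$ absorbs the semigroup of the stage on either side. At a point of the trajectory, let $F$ and $G$ be the conditional expectations of $f(X)$ and $g(X^\theta)$ given the current state. Put $p=\nabla f(X)$ and $q=\nabla g(X^\theta)$.

Direct differentiation gives $[\partial_0,D_j^*D_j]=uAD_j$ and $[\partial_i,D_j^*D_j]=-n_j^iD_j$ for $i=1,2$. By Duhamel's formula, $\partial_iG=s\,\E[J_iq\,|\,\text{state}]$ for $i=0,1,2$. The matrices $(J_0,J_1,J_2)$ start from $({\rm Id},0,0)$ at the end of the trajectory and evolve along it, in the reverse direction, by
\begin{equation}
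J_0'=-uAJ_D,\qquad J_i'=n_j^iJ_D\quad(i=1,2),\qquad J_D:=J_0-n_j^1J_1-n_j^2J_2. \label{tangent}
\end{equation}
By reversibility the same holds for $F$ and $p$, with (\ref{tangent}) solved from the beginning of the trajectory. We distinguish the two solutions by superscripts. Within a stage $J_D'=-({\rm Id}+uA)J_D$, so $J_D$ decays at rate at least $3/4$. The representation therefore extends to infinite stages by dominated convergence. All the matrices are bounded by $K$, and $J_0={\rm Id}+\Oh(u)$. Integrating out $z$ gives (\ref{comm}), with $J$ the final value of $J_0^F$. It follows that
\begin{equation}
\langle f,Q_u^\theta\cL g\rangle=-\E[Jp\cdot q]. \label{QL}
\end{equation}

The measure $\hat\pi$ does not depend on $s$, while $s\partial_sD_j=\partial_0$ and $s\partial_s=2u\partial_u$. Differentiating the Dirichlet form of each stage, and using Duhamel's formula and the Markov property, we get
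\begin{equation}
2\partial_u\langle f,Q_u^\theta g\rangle=-\sum_{j=1}^3\int_{\text{stage }j}\E\big[J_0^Fp\cdot J_D^Gq+J_D^Fp\cdot J_0^Gq\big]\dd r. \label{du}
\end{equation}
In an infinite stage the first term is integrated over the path ending at the exit point, where $J_0^F$ has reached its limit. The second is integrated over the other path, where $J_0^G$ has reached its limit.

Let $\Gamma_j$ be the integral of $J_D$ over stage $j$. Up to $\Oh(u)$, and omitting factors ${\rm Id}$, equation (\ref{tangent}) gives
\[
\Gamma^F=(\kappa_1,\ \kappa_2,\ \kappa_3(1+\kappa_1)),\qquad\Gamma^G=(\kappa_1(1+\kappa_3),\ \kappa_2,\ \kappa_3).
\]
These six numbers sum to $2\theta$, so (\ref{QL}) and (\ref{du}) give (\ref{defect}).

For the complete step we keep one more order. Let $a_j$ and $b_j$ equal $u\int_0^\infty e^{-r}A\,\dd r$, where $A$ is evaluated at time $r$ before the exit from stage $j$ and at time $r$ after the entry, respectively. Crossing stage $j$ in the reverse direction with initial value $J_D$ produces $\Gamma_j=(1-a_j)J_D$ and adds $-a_jJ_D$ to $J_0$, up to $\Oh(u^2)$. The values after each crossing are therefore
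\[
\begin{array}{c|ll}
j&\Gamma_j^G&J_0^G\\ \hline
3&1-a_3&1-a_3\\
2&1-a_3-a_2&1-a_3-a_2\\
1&2-2a_3-a_2-2a_1&1-a_3-a_2-2a_1 .
\end{array}
\]
The table for $F$ is obtained by exchanging the indices $1$ and $3$ and replacing $a$ by $b$. Thus, up to $\Oh(u^2)$, the matrix between $p$ and $q$ in (\ref{du}) is
\[
-(8-4a_1-4a_2-8a_3-8b_1-4b_2-4b_3),
\]
and $J=1-b_1-b_2-2b_3$. Hence
\[
\Theta=2a_1+2a_2+4a_3-2b_2-6b_3+\Oh(u^2).
\]
Jointly with $X$, the points occurring in $a_1,a_2,a_3$ have the laws of $X^1,X^2,X^4$. Those in $b_2,b_3$ have the laws of $X^{1+\kappa},X^{2+2\kappa}$ with $\kappa=1-e^{-r}$. Since $e^{-r}\dd r=\dd\kappa$, this is (\ref{refined}). $\square$\medskip

We shall mostly use (\ref{defect}) in the following form. For $\nu=f\pi$, a time-dependent function $\varphi_t$ and $t=t_0+\theta u$, the Cauchy--Schwarz inequality gives
\begin{equation}
\Big|\frac{\dd}{\dd u}\nu Q_u^\theta\varphi_t-\theta\,\nu Q_u^\theta(\partial_t+\cL)\varphi_t\Big|\le Ku\sqrt{I(\nu)}\,\|\nabla\varphi_t\|_{\nu Q_u^\theta}. \label{basic}
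\end{equation}

\begin{lemma}\label{lem2}
We have $W_2^2(\nu,\nu Q_u^1)\le3uH(\nu)$ and
\[
I(\nu Q_u^\theta)\le(1+Ku)I(\nu),\qquad uI(\nu Q_u^\theta)\le K\big[H(\nu)-H(\nu Q_u^\theta)\big].
\]
\end{lemma}

\Proof The first displayed bound follows from (\ref{comm}) and the conditional Cauchy--Schwarz inequality. Let $\nu=f\pi$, $\bar f=R_uf$ and $\nu_y=fR_u(y,\cdot)/\bar f(y)$. Write $Y=X+sz_1$ for the first conserved quantity of the stationary trajectory. Since $Q_u^{\theta*}f(X^\theta)=\E[\bar f(Y)|X^\theta]$, Jensen's inequality gives
\[
\E\big[\bar f(Y)\,{\rm KL}(\nu_Y|R_u(Y,\cdot))\big]=H(\nu)-\E(\bar f\log\bar f)(Y)\le H(\nu)-H(\nu Q_u^\theta).
\]
The measures $\nu$ and $\nu Q_u^1$ are the mixtures of $\nu_Y$ and $R_u(Y,\cdot)$ with weight $\bar f(Y)$. So (\ref{tal}) gives the Wasserstein bound.

Next, $u\nabla\log\bar f(y)$ is the difference of the means of $\nu_y$ and $R_u(y,\cdot)$. By (\ref{tal}), the quantity $u\,\E(|\nabla\bar f|^2/\bar f)(Y)$ is at most three times the entropy drop. After stage one we have $F=\bar f(x+sz_1)$. Solving (\ref{tangent}) from $({\rm Id},{\rm Id},0)$ through the remaining stages yields $\nabla Q_u^{\theta*}f(X^\theta)=\E[J_0\nabla\bar f(Y)|X^\theta]$ with $\|J_0\|\le K$. The Cauchy--Schwarz inequality completes the proof. $\square$\medskip

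We turn to the Kolmogorov equation. Fix a final time $S\le1$ and a test function with $|\varphi|\le1$, and put
\[
\rho_t=S-t,\qquad g_t=P_{S-t}\varphi,\qquad q_t=\nabla g_t,\qquad w_t=P_{S-t}\varphi^2-g_t^2\in[0,1].
\]
Then $(\partial_t+\cL)q_t=Aq_t$ and $(\partial_t+\cL)w_t\le0$, so that $P_rw_{t+r}\le w_t$. We measure derivatives of $g_t$ against the conditional variance $w_t$, because these variances can later be summed over all windows.

\begin{lemma}\label{lem3}
We have $|q_t|^2+|\nabla w_t|^2\le Kw_t/\rho_t$ and $|\nabla q_t|^2\le Kw_t/\rho_t^2$. For every $\nu$,
\[
\|\partial_tq_t\|_\nu^2\le K\big(\rho_t^{-3}\nu w_t+\rho_t^{-2}I(\nu)\big).
\]
\end{lemma}

\Proof The bound on $q_t$ is (\ref{revP}). At a given point $x$ we have $\nabla w_t=\nabla P_{S-t}(\varphi-b)^2$ with the constant $b=g_t(x)$. Also $P_{S-t}(\varphi-b)^4\le4w_t$ at $x$, so (\ref{revP}) applies again. With $r=\rho_t/2$,
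\[
q_t=P_rq_{t+r}-\int_0^rP_{r'}(Aq_{t+r'})\dd r'.
\]
Apply (\ref{revP}) to each component and sum the squares. Since $P_{r'}|q_{t+r'}|^2\le Kw_t/\rho_t$ for $r'\le r$, the bound on $\nabla q_t$ follows.

Finally let $g=g_{t+r}$, let $\nu'=\nu P_r$ have density $F$, and put $p=\nabla\log F$. As $\partial_tq_t=-\nabla P_r\cL g$, inequality (\ref{revP}) gives $\|\partial_tq_t\|_\nu^2\le K\rho_t^{-1}\nu'(\cL g)^2$. Two integrations by parts show that
\[
\nu'(\cL g)^2=\nu'\big[|\nabla^2g|^2+\nabla g\cdot A\nabla g+p\cdot\nabla^2g\nabla g-(p\cdot\nabla g)\cL g\big].
\]
By Young's inequality,
\[
\nu'(\cL g)^2\le K\nu'\big[|\nabla^2g|^2+|\nabla g|^2+|p|^2|\nabla g|^2\big]\le K\big(\rho_t^{-2}\nu w_t+\rho_t^{-1}I(\nu)\big).\quad\square
\]

By (\ref{refined}), the leading error involves the operator $\cM g=\nabla^*(A\nabla g)$. This contains third derivatives of $V$, on which we have no bound. The next lemma shows that they disappear after integration in time. Call a function $k$ on $[t_0,S-h]$ \emph{localized at} $t_0$ if, for all $t$ in this interval,
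\[
|k(t)|+\big(\text{total variation of $k$ on }[t,S-h]\big)\le Khe^{-c(t-t_0)/h}.
\]

\begin{lemma}\label{lem4}
Let $k$ be localized at $t_0\le S-h$, and put
\begin{equation}
U_t=\int_t^{S-h}k(t')P_{t'-t}\cM g_{t'}\,\dd t'. \label{U}
\end{equation}
Then for every $\nu$,
\[
\|\nabla U_{t_0}\|_\nu\le K\rho_{t_0}^{-1}\big(h\sqrt{\nu w_{t_0}}+h^2\sqrt{I(\nu)}\big).
\]
\end{lemma}

\Proof Write $\rho=\rho_{t_0}$ and $\nu_t=\nu P_{t-t_0}$, so that $\nu_tw_t\le\nu w_{t_0}$ and $I(\nu_t)\le KI(\nu)$. On $[t_0,S-h]$ we have $\rho/\rho_t\le1+(t-t_0)/h$. Hence powers of $\rho_t$ may be replaced by powers of $\rho$ in the integrals below.

Let $\alpha_t=Aq_t$. The third derivatives of $V$ cancel in the curl of this field:
\[
\Omega_{il}:=\frac{\partial\alpha_l}{\partial x_i}-\frac{\partial\alpha_i}{\partial x_l}=(\nabla^2g_t\,A-A\nabla^2g_t)_{il},\qquad|\Omega_t|\le K\sqrt{w_t}/\rho_t .
\]
Commuting derivatives gives $\nabla\nabla^*\alpha=(A-\cL)\alpha+\nabla^*\Omega$, where $\nabla^*$ acts on each row. By (\ref{grad}),
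\[
\nabla U_{t_0}=-\int k\,\partial_t(\bP_{t-t_0}\alpha_t)\dd t+\int k\,\bP_{t-t_0}(A\partial_tq_t)\dd t+Z_{t_0},
\]
where $Z_t=\int_t^{S-h}k(t')\bP_{t'-t}\nabla^*\Omega_{t'}\dd t'$. After integration by parts in $t$, the first term has norm at most $Kh(\nu w_{t_0}/\rho)^{1/2}$. By Lemma~\ref{lem3}, the second has norm at most $Kh^2(\rho^{-3/2}\sqrt{\nu w_{t_0}}+\rho^{-1}\sqrt{I(\nu)})$.

The third satisfies $(\partial_t+\cL-A)Z=-k\nabla^*\Omega$ and $Z_{S-h}=0$. With $p_t=\nabla\log(\dd\nu_t/\dd\pi)$,
\begin{align*}
\frac{\dd}{\dd t}\|Z\|_{\nu_t}^2&=2\nu_t\big[|\nabla Z|^2+Z\cdot AZ-k\,\nabla Z:\Omega-k\,Z\cdot\Omega p_t\big]\\
&\ge-2\|Z\|_{\nu_t}^2-Kk^2\rho_t^{-2}\nu w_{t_0}-K|k|\rho_t^{-1}\sqrt{I(\nu)}\,\|Z\|_{\nu_t}.
\end{align*}
Gronwall's lemma gives $\|Z_{t_0}\|_\nu\le K\rho^{-1}(h^{3/2}\sqrt{\nu w_{t_0}}+h^2\sqrt{I(\nu)})$. Since $h\le\rho\le1$, the three bounds imply the claim. $\square$\medskip

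We can now expand the one-step error. Define
\[
k_\tau(t)=t\int\theta^{-2}1_{\{0\le t<\theta\tau/4\}}\,\gamma(\dd\theta).
\]
This function is supported in $[0,\tau]$ and has total variation $\Oh(\tau)$. Because $\gamma$ has mass zero,
\begin{equation}
\int k_\tau(t)\,\dd t=0. \label{zero}
\end{equation}

\begin{lemma}\label{lem5}
Let $t_0\le S-4h$, $\tau\le2h$, $I(\nu)\le v^2$ and $\nu^+=\nu Q_{\tau/4}$. Put
\begin{gather*}
\eta=\sqrt{\nu w_{t_0}}+h^{3/2}v,\qquad\cR=h^{5/2}v\eta/\rho_{t_0},\\
\Psi(t)=\nu P_{t-t_0}\cM g_t,\qquad\Psi^+(t)=\nu^+P_{t-t_0-\tau}\cM g_t .
\end{gather*}
Then, for $0\le u\le\tau/4$ and any $k$ localized at $t_0+\tau$,
\begin{gather}
\sqrt{\nu^+w_{t_0+\tau}}\le\sqrt{\nu Q_uw_{t_0+4u}}+Kh^{3/2}v, \label{wstep}\\
\nu^+g_{t_0+\tau}-\nu g_{t_0}=\int k_\tau(t-t_0)\Psi(t)\dd t+\Oh(\cR), \label{onestep}\\
\int_{t_0+\tau}^{S-h}k(t)\big(\Psi^+(t)-\Psi(t)\big)\dd t=\Oh(\cR). \label{shift}
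\end{gather}
\end{lemma}

\Proof Shift time so that $t_0=0$, and write $\rho=\rho_0$ and $\nu=f\pi$. Throughout the step $\rho_t\ge\rho/2\ge2h$. By Lemma~\ref{lem2}, $I(\nu Q_u^\theta)\le Kv^2$.

By (\ref{basic}) and Lemma~\ref{lem3}, the function $m(u)=\nu Q_u^\theta w_{\theta u}$ satisfies $m'\le Kh^{1/2}v\sqrt m$. This proves (\ref{wstep}), and also
\begin{equation}
\nu Q_u^\theta w_{\theta u}\le K\eta^2. \label{weta}
\end{equation}

Next we show that $q$ varies little along a numerical step. Let $\Delta_\theta=q_{\theta u}(X^\theta)-q_0(X)$ and $d_\theta(u)^2=\E f(X)|\Delta_\theta|^2$. Expand the square and apply (\ref{defect}) to each product of a function of $X$ and a function of $X^\theta$. With $q=q_{\theta u}$, its gradient and $A$ evaluated at $X^\theta$, this gives
\begin{align*}
(d_\theta^2)'&=2\theta\,\E f(X)\big[|\nabla q|^2+\Delta_\theta\cdot Aq\big]\\
&\quad+2\E\big[\nabla f(X)\cdot\Theta(\nabla q)\Delta_\theta-f(X)\,{\rm tr}\big(\nabla q_0(X)\,\Theta\,\nabla q\big)\big]\\
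&\le K\eta^2/\rho^2+K(\eta+hv)\,d_\theta/\rho .
\end{align*}
Here we used Lemma~\ref{lem3} and (\ref{weta}), and bounded the trace by $\|\Theta\|$ times the two Hilbert--Schmidt norms. As $d_\theta(0)=0$ and $h^2v\le h^{1/2}\eta$, we obtain
\begin{equation}
d_\theta(u)\le Kh^{1/2}\eta/\rho. \label{qvar}
\end{equation}

The left-hand side of (\ref{onestep}) is the integral over $0\le u\le\tau/4$ of (\ref{refined}) with $g=g_{4u}$. The term with $\Theta'$ contributes $\Oh(h^3v\eta\rho^{-1/2})=\Oh(\cR)$. In the other term, replace $q_{4u}(X^4)$ by $q_{\theta u}(\hat X^\theta)$. This changes the expectation by at most $v(d_4+d_\theta)$, hence the integral by $\Oh(\cR)$, in view of (\ref{qvar}). By (\ref{comm}) the new expectation is
\[
\E\big[\nabla f(X)\cdot(Aq_{\theta u})(X^\theta)\big]=\nu Q_u^\theta\cM g_{\theta u}+\Oh(uv\eta\rho^{-1/2}).
\]
Therefore
\begin{equation}
\nu^+g_\tau-\nu g_0=\int\gamma(\dd\theta)\int_0^{\tau/4}u\,\nu Q_u^\theta\cM g_{\theta u}\,\dd u+\Oh(\cR). \label{almost}
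\end{equation}

Fix $\theta$ and define $U_t$ by (\ref{U}) with $k(t)=t\theta^{-2}1_{\{t<\theta\tau/4\}}$. Then $(\partial_t+\cL)U_t=-k(t)\cM g_t$ and $U_{\theta\tau/4}=0$. By Lemma~\ref{lem4} and (\ref{weta}),
\begin{equation}
\|\nabla U_{\theta u}\|_{\nu Q_u^\theta}\le Kh^{1/2}\eta/\rho. \label{gradU}
\end{equation}
Integrating (\ref{basic}) with $\varphi_t=U_t$ shows that the inner integral in (\ref{almost}) equals $\nu U_0+\Oh(\cR)=\int k\Psi\,\dd t+\Oh(\cR)$. This proves (\ref{onestep}).

For (\ref{shift}), extend the given $k$ by zero to $[0,\tau)$. It is then localized at every point of $[0,\tau]$, so (\ref{gradU}) holds with $\theta=4$. Now $(\partial_t+\cL)U_t=0$ for $t<\tau$. Hence (\ref{basic}) gives $\nu^+U_\tau-\nu U_0=\Oh(\cR)$, which is (\ref{shift}). $\square$\medskip

The function $\Psi$ may oscillate on the scale of a step, so (\ref{zero}) does not make an individual local error small. The random grid makes their sum small.

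\begin{lemma}\label{lem6}
Start a normalized window from $\nu$, with $I(\nu)\le v^2$, and let $\bar\nu_t$ be the law of the method with output time $t$. With $\delta=h^{3/2}\log(1/h)$,
\[
|\bar\nu_S\varphi-\nu P_S\varphi|\le K\big(\delta v\sqrt{\nu w_0}+\delta^2v^2\big).
\]
\end{lemma}

\Proof Let $0=t_0<t_1<\cdots$ be the grid before shortening, with increments $\tau_j$. Let $\nu_t$ be the law at output time $t$ given the grid, so that $\bar\nu_t=\E\nu_t$. By Lemma~\ref{lem2}, $I(\nu_t)\le Kv^2$. Put
\[
\bar w=\sup_{t\le S}\bar\nu_tw_t,\qquad N=\min\{j:t_j>S-4h\}.
\]
By (\ref{basic}) and Lemma~\ref{lem3}, the steps after $t_N$ contribute
\[
\E|\nu_Sg_S-\nu_{t_N}g_{t_N}|\le Khv\int_{(S-4h)_+}^S\E\sqrt{\nu_tw_t/\rho_t}\,\dd t\le Kh^{3/2}v\sqrt{\bar w}.
\]
If $S<4h$ there are no other steps. Otherwise $N\ge1$ and $2h\le\rho_{t_N}\le4h$.

Define $\chi(t)=\E\sum_{j\ge0}k_{\tau_j}(t-t_j)$, the convolution of $\E k_{\tau_0}$ with the renewal measure. By (\ref{zero}), the Lebesgue part of (\ref{stone}) contributes nothing for $t\ge2h$. Rescaling (\ref{stone}) thus shows that $\chi$ is localized at $0$. It vanishes for $t<0$ and solves the renewal equation
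\[
\chi(t)=\E[k_{\tau_0}(t)+\chi(t-\tau_0)].
\]
Let $\Psi_j,\eta_j,\cR_j$ be the quantities of Lemma~\ref{lem5} at time $t_j$ with the law $\nu_{t_j}$. They do not depend on $\tau_j$. Put
\[
\Phi_j=\int_{t_j}^{S-h}\chi(t-t_j)\Psi_j(t)\dd t .
\]
On $\{j<N\}$, combine (\ref{onestep}), the renewal equation and (\ref{shift}) to get
\[
\E\big[\nu_{t_{j+1}}g_{t_{j+1}}-\nu_{t_j}g_{t_j}+\Phi_{j+1}-\Phi_j\,\big|\,t_0,\ldots,t_j\big]=\Oh(\cR_j).
\]
If $f_j$ is the density of $\nu_{t_j}$, then $|\Psi_j(t)|=|\langle\nabla P_{t-t_j}f_j,Aq_t\rangle|\le Kv\eta_jh^{-1/2}$ for $t\le S-h$. Hence $|\Phi_j|\le Kh^{3/2}v\eta_j$. Summing over $j<N$ gives
\[
|\E\nu_{t_N}g_{t_N}-\nu g_0|\le Kh^{3/2}v\Big(\eta_0+\E\sum_{j=1}^N\frac{h\eta_j}{\rho_{t_j}}\Big).
\]
By (\ref{wstep}) the last sum is at most $K\int_0^{S-2h}(\sqrt{\nu_tw_t}+h^{3/2}v)\rho_t^{-1}\dd t$. Altogether,
\begin{equation}
|\bar\nu_S\varphi-\nu P_S\varphi|\le K\delta v\big(\sqrt{\bar w}+\delta v\big). \label{prelim}
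\end{equation}

To bound $\bar w$, apply (\ref{prelim}) with a final time $S'\le S$ and the test function $w_{S'}$. Its conditional variance at time $t$ is at most $P_{S'-t}w_{S'}^2\le w_t$. Thus
\[
\bar\nu_{S'}w_{S'}\le\nu w_0+K\delta v\big(\sqrt{\bar w}+\delta v\big).
\]
Taking the supremum over $S'$ gives $\bar w\le2\nu w_0+K\delta^2v^2$, and the lemma follows. $\square$

\begin{theorem}\label{thm1}
Let Assumption~3.1 hold, and let $\bar X$ be the method of Section~2 with $h=1/(nL)$, $n\ge2$. There is an absolute constant $K$ such that, for every initial law $\mu$ and every $T\ge1/L$,
\[
d_{\rm TV}\big({\rm Law}\,\bar X(T),{\rm Law}\,X(T)\big)\le K\,\frac{\log n}{n^{3/2}}\,\sqrt{H(\mu)}.
\]
\end{theorem}

\Proof Rescale so that $L=1$. Write $H=H(\mu)$ and $\delta=n^{-3/2}\log n$. We may assume $\delta^2H\le1$, since otherwise the bound is trivial. Suppose first that the extra regularity holds, and let $|\varphi|\le1$.

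Let $0=T_0<\cdots<T_M=T$ be the window ends, the last window being cut at $T$. Let $\ell_i$ be the full length of the window starting at $T_i$. Let $\mu_i$ be the law of the method at $T_i$, so that $\mu_0=\mu Q^1_{\ell_0}$, and put $v_i^2=\ell_iI(\mu_i)$. We claim that
\begin{equation}
\sum_{i<M}v_i^2\le KH. \label{budget}
\end{equation}
Lemma~\ref{lem2} gives $v_0^2\le KH$. Consider a complete window with a fixed grid. By the same lemma, each stepsize times the Fisher information at the end of the window is at most $K$ times the entropy lost in that step. Sum over the steps, average over the grid, and use the convexity of $I$ and $H$. This gives $\ell_iI(\mu_{i+1})\le K[H(\mu_i)-H(\mu_{i+1})]$. Since $\ell_{i+1}\le2\ell_i$, the claim follows.

Put $G_i=P_{T-T_i}\varphi$ and
\[
\sigma_i^2=\mu_i\big(P_{T_{i+1}-T_i}G_{i+1}^2-G_i^2\big),\qquad\epsilon_i=\delta v_i\sigma_i+\delta^2v_i^2 .
\]
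The conditional variance of $G_{i+1}^2$ is at most four times that of $G_{i+1}$. Lemma~\ref{lem6}, applied to these two test functions, therefore gives
\[
|\mu_{i+1}G_{i+1}-\mu_iG_i|\le K\epsilon_i,\qquad|\mu_{i+1}G_{i+1}^2-\mu_iG_i^2-\sigma_i^2|\le K\epsilon_i .
\]
Let $\Sigma=\sum_i\sigma_i^2$. By (\ref{budget}), $\sum_i\epsilon_i\le K\delta\sqrt H\,(\sqrt\Sigma+1)$. Summing the second inequality gives $\Sigma\le1+K(\sqrt\Sigma+1)$, hence $\Sigma\le K$. Summing the first gives $|\mu_M\varphi-\mu_0G_0|\le K\delta\sqrt H$. Since $T\ge1$, the function $G_0$ is $K$-Lipschitz by (\ref{revP}). So Lemma~\ref{lem2} yields
\[
|\mu_0G_0-\mu G_0|\le K\sqrt{\ell_0H}\le K\delta\sqrt H .
\]
Smooth test functions suffice to determine total variation, so the regular case is proved.

By truncation and mollification, any density of finite entropy is an $L^1(\pi)$ limit of densities of the regular kind whose entropies converge. Finally, convolve $V$ with a smooth even probability density supported in a ball of radius $r$. This preserves the Hessian bound and makes all higher derivatives bounded. It changes $V$ by at most $r^2$ and $\nabla V$ by at most $r$. As $r\to0$, the entropy of $\mu$ converges, and the kernels $R_u(y,\cdot)$ converge in total variation uniformly in $u$ and $y$. The law of $X(T)$ converges in total variation by Girsanov's theorem. The estimate passes to the limit. $\square$\medskip

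We now count force evaluations, with no restriction on the computation between them. The only external input is the following special case of \cite[Theorem~1]{Guo}, which builds on \cite{OAI}. \textit{Let $d\ge2$, $U\in C^2(\R^d)$ and $\alpha\,{\rm Id}\le\nabla^2U\le2\alpha\,{\rm Id}$. For every $\lambda>0$, $\varepsilon'\in(0,1/4)$ and given point $y$, the density proportional to $e^{-U}$ can be sampled within total variation $\varepsilon'$ using at most}
\begin{equation}
K_\lambda\big(d+1/\varepsilon'+|\nabla U(y)|^2/\alpha\big)^\lambda \label{oracle}
\end{equation}
\textit{evaluations of $\nabla U$, where $K_\lambda$ depends only on $\lambda$.}

\begin{theorem}\label{thm2}
Let Assumption~3.1 hold with $d\ge2$. Let $T\ge1/L$, $0<\varepsilon<1$ and $\lambda>0$, and let $H\ge H(\mu)$ be given. From one sample of $\mu$, a sample within total variation $\varepsilon$ of the law of $X(T)$ can be produced with at most
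\[
K_\lambda\,LT\Big(1+\frac H{\varepsilon^2}\Big)^{1/3}\Big(\frac{dLT(1+H)}{\varepsilon}\Big)^\lambda
\]
evaluations of $\nabla V$.
\end{theorem}

\Proof Take $L=1$ and $n=\lceil K(1+H/\varepsilon^2)^{1/3}\log(2+H/\varepsilon^2)\rceil$, with $K$ so large that the error in Theorem~\ref{thm1} is at most $\varepsilon/2$. The method makes at most $M=\lceil Kn(T+\log n)\rceil$ draws. Each has the form covered by (\ref{oracle}), with $\alpha=3/(4u)$ and $\nabla U(y)=\nabla V(y)$.

Given the grid, the law of $(x,z)$ at every stage has entropy at most $H$ relative to $\hat\pi$. By (\ref{subg}) and the entropy inequality, $\E(|\nabla V(x)|^2+|z|^2)\le K(H+d)$. Since $y=x+s\,n_j\cdot z$, the same bound holds for $\E|\nabla V(y)|^2$. Thus, with probability at least $1-\varepsilon/4$, every draw has $|\nabla V(y)|^2\le KM(H+d)/\varepsilon$. Stop with an arbitrary output if this test fails, and otherwise perform each draw with accuracy $\varepsilon'=\varepsilon/(4M)$.

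Coupling with the exact draws shows that the total error is at most $\varepsilon$. The cost is at most $K_\lambda M(M(H+d)/\varepsilon)^\lambda$. As $\lambda$ is arbitrary, this has the stated form. $\square$\medskip

The last theorem shows that the power of $H$ is sharp.

\begin{theorem}\label{thm3}
For every integer $m\ge100$ there are a Gaussian law $\mu$ on $\R^2$ and a finite family of smooth potentials, each with $\frac12{\rm Id}\le\nabla^2V\le2\,{\rm Id}$ and $H(\mu)\le Km^3$, with the following property. Any randomized algorithm which evaluates $V$ and its derivatives at no more than $m/2$ adaptively chosen points has total variation error at least $1/2$ at time $T=1$ for some member of the family.
\end{theorem}

\Proof Take $b(x)=\psi(x_1)x_2\phi(x_2)$ with $\|\nabla^2b\|\le1$. Here $\psi\ge0$ is smooth, nonzero and supported in $(0,1)$, and $\phi$ is smooth and compactly supported with $\phi(0)=1$. Put $\beta=10^{-3}$ and $\mu=\mathcal N((v,0),{\rm Id})$, with $v$ chosen below. Divide $[v/2,v]$ into $m$ intervals of length $\ell=v/(2m)$, with left ends $c_i$. For independent uniform signs $\omega_i$, set
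\[
V_\omega(x)=\frac{|x|^2}2-\beta\ell^2\sum_{i=1}^m\omega_i\,b\Big(\frac{x_1-c_i}\ell,\frac{x_2}\ell\Big).
\]
The bumps have disjoint supports, so the extra force $F_\omega=x-\nabla V_\omega$ is $\beta$-Lipschitz. The perturbation of the potential is bounded by $K\ell^2$, whence $H(\mu)\le Kv^2$.

Along the path $x^0(t)=(ve^{-t},0)$ the extra force points in the second coordinate direction. Hence
\[
r(t):=\int_0^te^{t'-t}F_\omega(x^0(t'))\dd t'=\Big(0,\sum_i\omega_ir_i(t)\Big),\qquad0\le r_i(t)\le e\,r_i(1)\quad(t\le1).
\]
The substitution $x_1=ve^{-t'}$ gives $r_*\le r_i(1)\le4r_*$, where $r_*=\beta\ell^2(ev)^{-1}\int\psi$. Put $\sigma^2=\sum_ir_i(1)^2$. Taking $v=Km^{3/2}$ with $K$ large ensures $\sigma\ge2/\beta$.

Write $X=x^0+O+r+y$, where $O$ is the stationary Ornstein--Uhlenbeck process driven by $B$ with $O(0)=X(0)-x^0(0)$. Then $y(0)=0$ and $y'=-y+F_\omega(X)-F_\omega(x^0)$. It follows that $|y(1)|\le\beta\int_0^1(|O|+|r|)\dd t$. With $s_\omega=\sum_i\omega_ir_i(1)$, the second coordinate satisfies
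\[
\E|X_2(1)-s_\omega|\le1+\beta(\sqrt2+e\sigma)\le4\beta\sigma .
\]
So $X(1)$ lies in the strip $\{|x_2-s_\omega|\le16\beta\sigma\}$ with probability at least $3/4$.

Each evaluation reveals at most one sign. Given all that the algorithm has seen, at least $m/2$ signs remain independent and uniform. By the Littlewood--Offord inequality \cite{Erd}, their contribution to $s_\omega$ lies in a given open interval of length $2r_*$ with probability at most $\sqrt{2/m}$. Since $\sigma\le4r_*\sqrt m$, the output lies in the strip with probability at most $(64\beta\sqrt m+1)\sqrt{2/m}\le1/4$. The error, averaged over $\omega$, is therefore at least $1/2$. $\square$

\begin{remark}
No method using $n^{1+o(1)}$ evaluations per unit time can have error $Kn^{-p}\sqrt{H}$ with $p>3/2$ under Assumption~3.1. Otherwise a choice of $n$ of order $H^{1/(2p)}$ would contradict Theorem~\ref{thm3}. Nor can $d^\lambda$ in Theorem~\ref{thm2} be replaced by a power of $\log d$. For ${\rm Id}\le\nabla^2V\le2\,{\rm Id}$, simulating (\ref{sde}) for a bounded time from a warm start samples $\pi$ to accuracy $1/10$, and this requires $\exp(c\log^{1/3}d)$ evaluations \cite{ZS}.
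\end{remark}

\section{Discussion}

\textbf{1.} Theorem~\ref{thm1} applies directly to metastable systems. If $\mu$ is $\pi$ conditioned on a set $C$, then $H(\mu)=\log(1/\pi(C))$. The probability of finding the system in any other set at any time $T\ge1/L$ is thus reproduced with error at most
\[
K(Lh)^{3/2}|\log Lh|\sqrt{\log(1/\pi(C))}.
\]
The height of the barriers, the number of wells and the number of particles do not enter. Similarly, take $\mu\propto(2+\psi)\pi$ with $|\psi|\le1$, so that $H(\mu)\le\log3$. It follows that every equilibrium correlation function $\E\,\psi(X(0))\varphi(X(T))$ with $|\varphi|\le1$ has error at most $K(Lh)^{3/2}|\log Lh|$.

\textbf{2.} In \cite{LMT} the leading local error has mean zero under $\pi$, and exponential mixing turns this into a gain of one order at large times. Here the whole local error vanishes at equilibrium, and (\ref{basic}) bounds it in terms of the Fisher information. Mixing is then not needed. The total entropy dissipation is at most $H(\mu)$ and the total variance of a bounded observable is at most one, however slowly either accumulates. The delayed reuse of noise gives (\ref{zero}), and the random grid converts (\ref{zero}) into the extra half order.

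\textbf{3.} The entropy is of order one when the initial density is bounded by a constant, and it is typically proportional to $d$ after a change of temperature. A deterministic initial point has infinite entropy. It can be handled by a first Euler--Maruyama step of small length $t$, after which the entropy grows only like $\frac d2\log(1/t)$ as $t\to0$.

\textbf{4.} Some questions remain. Theorem~\ref{thm3} concerns fixed time and accuracy, and we do not claim that the dependence on $T$ and $\varepsilon$ in Theorem~\ref{thm2}, or the logarithm in (\ref{main}), is optimal. The bound (\ref{main}) is for the law at one time, not for the law of the whole path. Theorem~\ref{thm2} is a statement about oracle complexity, with an unquantified constant $K_\lambda$, and we have not tested the method numerically. Any sufficiently accurate sampler for $R_u$ can be used in (\ref{scheme}), since Theorem~\ref{thm1} does not depend on \cite{OAI,Guo}.

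\section{Summary}

We have constructed an integrator for stochastic gradient systems with bounded Hessian whose total variation error is of order $(Lh)^{3/2}\sqrt H$, up to a logarithm. The bound holds in the transient and in the steady state, with a constant independent of the dimension, the time horizon and the rate of mixing. Up to subpolynomial factors, the number of force evaluations per unit of $LT$ needed to reach a fixed accuracy is at most $(1+H)^{1/3}$, and this exponent is optimal.

\end{document}
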